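\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\GSpin}{GSpin}
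\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title{$S$-integrality for K3 surfaces over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $S$-integrality theorems for special divisors on GSpin Shimura varieties of dimension at least three over number fields. Fix an algebraic point $x$ lying on no special divisor and a finite set of primes $S$, and let $m$ run over the positive integers represented by the underlying lattice. If $x$ has real multiplication, or complex multiplication by a field of degree greater than two, then $x$ meets $Z(m)$ at a prime outside $S$ for all but finitely many $m$. For an arbitrary $x$, with no condition on its reduction, the number of exceptions in $[R,e^R]$ is bounded independently of $R$.

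There are two new inputs. The first is a lattice structure on the branches of special divisors in a $p$-adic polydisc, which we obtain in the same way for good and bad reduction. The second is an improvement of Liouville's inequality by Runge's method on congruence covers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Jiang and Shankar \cite{JS26} showed that a generically ordinary curve in a mod $p$ GSpin Shimura variety, contained in no special divisor, meets all but finitely many special divisors of index prime to $p$ away from any given finite set of points. We study the same question with the curve replaced by the ring of integers of a number field.

Let $Y$ be a K3 surface over a number field $K\subset\bC$, of geometric Picard rank at most $17$. Write $T$ for its transcendental lattice and $E$ for the field of Hodge endomorphisms of $T_\bQ$. This field is totally real or CM \cite{Zar83}. Let $S$ be a finite set of primes outside which $Y$ has a smooth projective model. Let $\cE(Y,S)$ be the set of integers $m>0$ such that $T$ represents $-2m$, and yet for no $\fp\notin S$ is there a class
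\[
\alpha\in\Pic(Y_{\bar\fp}),\qquad \alpha\perp\Pic(Y_{\bar K}),\qquad \alpha^2=-2m .
\]

\begin{theorem}\label{thm:K3}
Let $Y$ and $S$ be as above.
\begin{enumerate}
\item If $E$ is neither $\bQ$ nor an imaginary quadratic field, then $\cE(Y,S)$ is finite.
\item In all cases there is a constant $r$ such that $\cE(Y,S)$ has at most $r$ elements in $[R,e^R]$, for every $R\geq1$.
\end{enumerate}
\end{theorem}

By (2), there are $O(\log^*R)$ exceptions up to $R$. Here $\log^*R$ is the number of times one has to take a logarithm to bring $R$ below $1$.

Theorem \ref{thm:K3} comes from a statement about Shimura varieties. Let $(L,Q)$ be an integral quadratic lattice of signature $(b,2)$ with $b\geq3$. Let $X$ be a geometric component of its GSpin Shimura variety at a neat level, and let $Z(m)$ be the special divisors on $X$; see Section \ref{sec:prelim}. Given $x\in X(K)$, fix a separated flat model of $X$ of finite type over $\cO_{K,S}$ to which $x$ extends. We call $x$ \textbf{$S$-integral} with respect to $Z(m)$ if the closures of $x$ and $Z(m)$ in this model are disjoint. We say that $x$ has \textbf{real multiplication} if the Hodge structure that it defines on $L_\bQ$ has a self-adjoint endomorphism which is not a scalar. This includes complex multiplication by a field of degree greater than two.

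\begin{theorem}\label{thm:main}
Suppose that $x\in X(K)$ lies on no special divisor. Let $\cE(x,S)$ be the set of $m>0$ represented by $L$ such that $x$ is $S$-integral with respect to $Z(m)$.
\begin{enumerate}
\item If $x$ has real multiplication, then $\cE(x,S)$ is finite.
\item In all cases, $\#\big(\cE(x,S)\cap[R,e^R]\big)$ is bounded independently of $R\geq 1$.
\end{enumerate}
\end{theorem}

\begin{remark}
One expects $\cE(x,S)$ to be finite for every $x$. We do not prove this for points without real multiplication, and in particular not for Hodge generic points. Our argument reduces it to replacing $O$ by $o$ in the Liouville inequality of Proposition \ref{prop:liouville}(1). We also do not treat $b\leq2$.
\end{remark}

\subsubsection{Picard rank jumps}
Charles \cite{Cha18} proved that two elliptic curves over a number field become geometrically isogenous at infinitely many primes. Shankar, Shankar, Tang and Tayou \cite{SSTT22} proved that a point $x$ as above meets $\bigcup_mZ(m)$ at infinitely many primes, provided that it has potentially good reduction everywhere. Tayou \cite{Tay24} removed this proviso. These works bound local intersection numbers on average over $m$, or over a square class of $m$. The same is true in characteristic $p$ of \cite{MST22} and \cite{Hua26}. Theorem \ref{thm:main} applies to far thinner sets.

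\begin{corollary}
Let $x$ be as in Theorem \ref{thm:main}, and let $\Delta$ be an infinite set of positive integers represented by $L$. Suppose that $x$ has real multiplication, or that $\#(\Delta\cap[1,R])/\log^*R$ is unbounded. Then $x$ meets $\bigcup_{m\in\Delta}Z(m)$ at infinitely many primes.
\end{corollary}

Finiteness of $S$-integral special points was proved by Baker, Ih and Rumely \cite{BIR08} for $\mathbb{G}_m$ and for elliptic curves. On the modular curve, see Habegger \cite{Hab15} for $S=\varnothing$, and Herrero, Menares and Rivera-Letelier \cite{HMR24} for the case where $x$ is a CM point.

\subsubsection{Application to cubic fourfolds}
For a prime $m\equiv1\pmod3$, the cubic fourfolds on Hassett's divisor $\cC_{6m}$ have an associated K3 surface \cite{Has00}. The following is a number field version of the application in \cite{JS26}.

\begin{theorem}\label{thm:cubic}
Let $Y$ be a smooth cubic fourfold over a number field which is not special, and let $S$ be a finite set of primes. For all but $O(\log^*R)$ of the primes $m\leq R$ with $m\equiv1\pmod3$, there is $\fp\notin S$ such that $Y_{\bar\fp}$ is the reduction of a cubic fourfold on $\cC_{6m}$. In particular, infinitely many reductions of $Y$ are reductions of cubic fourfolds with an associated K3 surface.
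\end{theorem}

\subsection{Method of proof}
We follow the local-global method of \cite{Cha18,SSTT22}. The height of $Z(m)$ has size $m^{b/2}\log m$. It is a sum of local intersection numbers with $x$, and one has to show that a fixed place contributes less than this. In characteristic $p$, \cite{JS26} does so by proving that formal special endomorphisms span a subspace defined over $\overline\bQ$ and then applying the subspace theorem. As explained there, this algebraicity is expected to fail over number fields. We use three other ingredients.

\subsubsection{A lattice at every place}
In a small $v$-adic polydisc around $x$, each special divisor is a union of hyperplane sections of the period quadric. We show that their normal vectors generate a lattice, which is positive definite when $v$ is finite (Theorem \ref{thm:lattice}). For good reduction this can be read off from the special fiber, and \cite{Tay24} analyses bad reduction using toroidal compactifications. Our proof does not distinguish the two cases. We enlarge the Shimura variety and tilt the branches until they pass through a common point in characteristic zero.

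\subsubsection{The closest branch}
The height of $Z(m)$ bounds the proximity of $x$ to any one branch. This Liouville inequality is the Diophantine bound of \cite{SSTT22}, where it is combined with the geometry of numbers; a related inequality for quartic surfaces appears in \cite{LS23}. We show that, for each individual $m$, a place contributes significantly only if a single branch comes within a constant factor of this bound (Proposition \ref{prop:closest}). Such branches obey a gap principle, which gives Theorem \ref{thm:main}(2).

\subsubsection{Runge's method on congruence covers}
At level $\ell$, the divisor $Z(m)$ breaks into pieces that are permuted by the deck group, and pieces in one orbit have essentially the same height. If $x$ has real multiplication, its Galois representation preserves a second quadratic form. The Galois orbit of one piece then carries only a fraction $O(1/\ell)$ of the total height. Letting $\ell$ grow, we improve the Liouville inequality by an arbitrary constant factor, which gives Theorem \ref{thm:main}(1). Using the Galois orbits on the components of a divisor is the idea of Runge's method; see \cite{Bom83,BP11}. Here the point is fixed and the divisor moves.

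\subsection*{Organization of the paper}
Section \ref{sec:prelim} fixes notation and collects lattice point estimates. In Section \ref{sec:global} we compute heights of special divisors and reduce Theorem \ref{thm:main} to a local statement, Theorem \ref{thm:local}. Section \ref{sec:lattice} constructs the local lattices. Section \ref{sec:dioph} contains the Diophantine estimates, and Section \ref{sec:proof} proves Theorem \ref{thm:local}. The applications are deduced in Section \ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

\subsection{GSpin Shimura varieties and special divisors}
References for this subsection are \cite{Kud97,Mad16,AGHMP18} and \cite[\S2]{SSTT22}. Put $V=L_\bQ$, $\hat L=L\otimes\hat\bZ$ and $[u,w]=Q(u+w)-Q(u)-Q(w)$. For a neat compact open subgroup $\sK\subset\GSpin(V)(\bA_f)$ stabilizing $\hat L$, let $M_\sK$ be the Shimura variety over $\bQ$ and $X=X_\sK$ its identity component. Every component is of this form for some lattice in the genus of $L$, and all these lattices represent the same integers. Shrinking $\sK$ and enlarging $K$ and $S$ can only enlarge $\cE(x,S)$, so we do this freely.

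The variety $M_\sK$ carries a Kuga--Satake abelian scheme $A$. It also carries a quadratic vector bundle $\bV$ with flat connection $\nabla$ and an isotropic line subbundle $\omega$. A geometric point $y$ has a positive definite $\bQ$-space $V(y)\subset\End(A_y)_\bQ$ of \textbf{special endomorphisms}. Over $\bC$ it consists of the rational vectors orthogonal to $\omega_y$. Each $\lambda\in V(y)$ has a de Rham realization in $\omega_y^\perp$, which determines it. It also has an adelic realization in $V\otimes\bA_f$, well defined up to $\sK$. Let $L(y)$ be the lattice of those $\lambda$ whose adelic realization lies in $\hat L$. We take $\sK$ small enough that $L(y)\subset\End(A_y)$.

A \textbf{weight} is a locally constant, compactly supported function $\varphi\colon V\otimes\bA_f\to\bZ_{\geq0}$. Let $\varphi$ be $\sK$-invariant and let $m\geq1$ be an integer. The pairs $(y,\lambda)$ with $Q(\lambda)=m$ and $\varphi(\lambda)\neq0$ form a smooth $\bQ$-scheme $\widetilde Z(m,\varphi)$ of pure dimension $b-1$. It is finite and unramified over $M_\sK$, and the de Rham realization of $\lambda$ is horizontal on it. Its push-forward, with multiplicities $\varphi(\lambda)$, is the \textbf{special divisor} $Z(m,\varphi)$. We put $Z(m)=Z(m,\one_{\hat L})$, and use the same symbols for the restrictions to $X$.

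\subsection{Period coordinates}
Let $x\in X(K)$. After enlarging $K$, the fiber $W=\bV_x$ is the orthogonal sum of a hyperbolic plane and of $K^b$ with the form
\[
Q(z)=z_1z_2+z_3^2+\dots+z_b^2 .
\]
Here the plane has an isotropic basis $\omega_0,\omega_0'$ with $\omega_0\in\omega_x$ and $[\omega_0,\omega_0']=1$. Note that the displayed form is absolutely irreducible in every characteristic.

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value of $\bQ_v$, and put $n_v=[K_v:\bQ_v]$. Give $W_v=W\otimes\overline{K_v}$ the maximum norm $\|\cdot\|_v$. Parallel transport identifies $\bV$ with the constant bundle $W_v$ on a $v$-adic neighbourhood of $x$. By the Kodaira--Spencer isomorphism, $y\mapsto\omega_y$ is a local isomorphism onto the quadric of isotropic lines. So there are analytic coordinates $z$ centred at $x$ in which $\omega$ is spanned by
\[
\omega(z)=\omega_0+z-Q(z)\omega_0' .
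\]
Let $\bB_v$ be the closed polydisc $\|z\|_v\leq\rho_v$, for a small $\rho_v\in|K_v^\times|_v$. Its points are always taken in $\overline{K_v}$. For $y\in\bB_v$ we regard $V(y)$ and $L(y)$ as subsets of $W_v$, by parallel transport. For $u\in W_v$ put
\[
\ell_u(z)=[\omega(z),u],\qquad \xi(u)=\ell_u(0)=[\omega_0,u].
\]

\begin{lemma}\label{lem:branches}
Let $y\in\bB_v$ and $u\in V(y)$, with $Q(u)=m$ and $\varphi(u)\neq0$. Then $u\in V(y')$, with the same value of $\varphi$, for every zero $y'\in\bB_v$ of $\ell_u$. For given $m$ and $\varphi$ only finitely many vectors $u$ arise in this way, and
\[
Z(m,\varphi)|_{\bB_v}=\sum_u\varphi(u)\divi\ell_u .
\]
\end{lemma}

We call these vectors the \textbf{branches} of $Z(m,\varphi)$ at $v$.

\begin{proof}
For archimedean $v$ this is the complex description of special divisors. Let $v$ be finite. Rescale $z$ so that $\bB_v$ is the unit polydisc, and scale $\ell_u$ to have Gauss norm one. Since $\ell_u$ has a zero, its reduction is nonconstant. The reduction either has degree one or has leading form proportional to $Q$. Hence it is absolutely irreducible, and so is $\ell_u$ in the Tate algebra.

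The part of $\widetilde Z(m,\varphi)$ above $\bB_v$ is finite over $\bB_v$, so it has finitely many geometric components. By horizontality, $u$ is constant on each of them. The image of a component is a closed analytic subset of dimension $b-1$ in the irreducible hypersurface $\ell_u=0$, so it is the whole hypersurface. Finally, a point of $\widetilde Z(m,\varphi)$ above $\bB_v$ is determined by $y$ and $u$. This gives the multiplicities.
\end{proof}

For a meromorphic function $g\neq0$ on $\bB_v$, let $|g|_{\bB_v}$ be its Gauss norm if $v$ is finite. If $v$ is archimedean, let $\log|g|_{\bB_v}$ be the average of $\log|g|$ over $\bB_v$. In both cases $|\cdot|_{\bB_v}$ is multiplicative. For analytic $g$ we have $|g|_{\bB_v}\geq|g(0)|_v$, with equality if $g$ has no zero. Define the \textbf{proximity} of $u\neq0$ to be
\[
\delta_v(u)=\log|\ell_u|_{\bB_v}-\log|\xi(u)|_v\ \in[0,\infty].
\]
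It depends only on the line through $u$, and it vanishes unless $\ell_u$ has a zero in $\bB_v$. Since $u\mapsto\ell_u$ is an injective linear map to polynomials of degree at most two,
\begin{equation}\label{eq:delta}
\delta_v(u)=\log\|u\|_v-\log|\xi(u)|_v+O(1).
\end{equation}

\subsection{Lattice points on quadrics}

\begin{lemma}\label{lem:count}
Let $\Lambda$ be a lattice of rank at most $b+2$ with a Euclidean norm $H$. Let $Q$ be a nondegenerate rational quadratic form on it, positive definite if the rank is less than $b+2$. Fix $C\geq1$ and put $\Lambda(m)=\{u\in\Lambda: Q(u)=m,\ H(u)\leq C\sqrt m\}$.
\begin{enumerate}
\item We have $\#\Lambda(m)\ll m^{b/2}$.
\item For every $\epsilon>0$ there is $\eta>0$ with the following property. Let $\Lambda'\subset\Lambda$ have finite index, and let $\cC$ be a symmetric convex body filling a fraction $\theta$ of the ball $H\leq C\sqrt m$. If $\theta/[\Lambda:\Lambda']\ll m^{-\epsilon}$, then $\#(\Lambda(m)\cap\Lambda'\cap\cC)\ll m^{b/2-\eta}$.
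\item Let $\Lambda'\subset\Lambda$ have rank at most $b+1$, with $Q$ positive definite on $\Lambda'_\bR$. If its shortest nonzero vector has length $\sqrt m/B$, then $\#(\Lambda(m)\cap\Lambda')\ll B^{\,b-1/3}$.
\end{enumerate}
The implied constants do not depend on $m$, $\Lambda'$ or $\cC$.
\end{lemma}

\begin{proof}
(1) After adding squares to $Q$ we may assume that the rank is $b+2\geq5$. The bound is then a standard consequence of the circle method \cite{HB96}.

(2) If the rank is at most $b+1$, then $Q$ is definite and $\#\Lambda(m)\ll m^{(b-1)/2+o(1)}$. So let the rank be $b+2$. Minkowski's theorem for the polar body of $\cC$ gives a nonzero integral linear form on $\Lambda'$ which is $O(m^{1/2-\epsilon/(b+2)})$ on $\cC$. Thus our points lie on $O(1+m^{1/2-\epsilon/(b+2)})$ rational affine hyperplanes.

On each hyperplane, eliminate one coordinate with respect to a fixed basis of $\Lambda$. The equation $Q=m$ becomes a quadratic equation in $b+1$ variables whose quadratic part has rank at least $b\geq3$. Such an equation has $O(P^{\,b-1+o(1)})$ integral solutions of size at most $P$, uniformly in its coefficients \cite[Theorem 1.11]{BG17}. Taking $P\asymp\sqrt m$ gives the result.

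(3) We may assume $B\geq1/C$, since otherwise the set is empty. In rank one there are at most two points. In higher rank, the points have coordinates $O(B)$ in a reduced basis of $\Lambda'$. There are $O(B^{b-1})$ ways of fixing all but two coordinates. The remaining two lie on an ellipse, in a box of side $O(B)$. By Jarn\'ik's theorem \cite{Jar26} this leaves $O(B^{2/3})$ possibilities.
\end{proof}

\section{Arithmetic intersection theory}\label{sec:global}

From now on $x$ lies on no special divisor. Implied constants may depend on $x$, on the level, on the weights and on the polydiscs, but never on $m$.

\subsection{Heights of special divisors}
We only need heights up to $O(m^{b/2})$, and we define them so that they can be compared between levels. A \textbf{gauge} at $v$ is a homomorphism $|\cdot|_{(v)}\colon K(X)^\times\to\bR_{>0}$ extending $|\cdot|_v$, of the following kind.
\begin{itemize}
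\item For finite $v$, it is an absolute value whose residue field has transcendence degree $b$ over that of $v$.
\item For archimedean $v$, it is $f\mapsto\exp\int\log|f|\,d\mu$, where $\mu$ is a compactly supported probability measure of bounded density on $X_v(\bC)$.
\end{itemize}
For small $\rho_v$, the function $|\cdot|_{\bB_v}$ is a gauge. Indeed, at a finite place the $z_i$ agree with algebraic local parameters up to terms of smaller Gauss norm.

Let $X^*$ be the Baily--Borel compactification, and let $\cH$ be an ample line bundle on it. The variety $X^*$ is normal and its boundary has codimension at least two.

\begin{lemma}\label{lem:gauge}
Let $f=s/t$, where $s$ and $t$ are nonzero sections of $\cH^k$. For two given gauges at $v$, the values of $\log|f|_{(v)}$ differ by $O(k)$, uniformly in $f$.
\end{lemma}

\begin{proof}
Let $v$ be archimedean. Pull back to a resolution of $X^*$, and give $\cH$ a smooth metric with curvature $\theta$. The functions $k^{-1}\log(\|s\|/\sup\|s\|)$ are $\theta$-plurisubharmonic with supremum zero. Such functions form a bounded set in $L^1$ \cite{GZ05}. Hence $\log|f|_{(v)}=\log(\sup\|s\|/\sup\|t\|)+O(k)$ for each gauge.

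Let $v$ be finite, with uniformizer $\pi$. Choose a normal projective model of $X^*$ over the local ring of $v$, with an ample extension of $\cH$ (replacing $\cH$ by a power). Its section ring $R=\bigoplus R_k$ is normal and excellent, so it is analytically irreducible at $\fm=(\pi,R_{>0})$. A gauge corresponds to a divisorial valuation $\nu$, which takes nonnegative values on sections. Then $\sum s_k\mapsto\min_k(\nu(s_k)+k)$ is a divisorial valuation centred at $\fm$. By the theorem of Izumi and Rees \cite{Ree89}, it is at most a constant times $\ord_\fm$.

If $s\in R_k\setminus\pi R_k$, then $\ord_\fm s\leq k$, and so $0\leq\nu(s)\ll k$. Write $f=cs/t$ with $c\in K^\times$ and $s,t\in R_k\setminus\pi R_k$. Then $\log|f|_{(v)}=\log|c|_v+O(k)$ for each gauge.
\end{proof}

Enlarge $S$ so that it contains the archimedean places and so that the model of $X$ is smooth with geometrically irreducible fibers. At $v\notin S$ take the gauge given by the special fiber, and at $v\in S$ choose any gauge. By the product formula,
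\[
h(f)=\frac1{[K:\bQ]}\sum_vn_v\log|f|_{(v)}
\]
is a linear function on $(K(X)^\times/K^\times)\otimes\bQ$. Units on $X$ are constant, so $h(f)$ depends only on $\divi f$.

For a fixed weight $\varphi$, the classes of the $Z(m,\varphi)$ in $\Pic(X)_\bQ$ are Fourier coefficients of a holomorphic modular form of weight $1+b/2>2$ \cite{Bor99,YZZ09}. So there are fixed divisors $D_1,\dots,D_n$, none containing $x$, and elements $f_m\in K(X)^\times\otimes\bQ$ such that
\begin{equation}\label{eq:fm}
\divi f_m=Z(m,\varphi)-\sum_ia_i(m)D_i,\qquad a_i(m)=O(m^{b/2}).
\end{equation}
We put $h(m,\varphi)=h(f_m)$.

\begin{proposition}\label{prop:formal}
Up to $O(m^{b/2})$, the number $h(m,\varphi)$ is independent of the $D_i$, of the gauges, of $K$ and of $\sK$. Up to the same error it is additive in $\varphi$, and it is unchanged when $\varphi$ is translated by a fixed element of $\Spin(V)(\bQ)$.
\end{proposition}

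\begin{proof}
On the finite dimensional space of principal divisors with a fixed support, $h$ is linear. This gives independence of the $D_i$ and additivity.

The poles of $f_m$ lie on fixed divisors and have order $O(m^{b/2})$. So for $N$ divisible enough, $f_m^N$ is a ratio of sections of $\cH^k$ with $k=O(Nm^{b/2})$. Independence of the gauges follows from Lemma \ref{lem:gauge}.

Gauges extend to finite extensions of $K$, and they restrict to gauges along a finite \'etale map $X_{\sK'}\to X_\sK$. At almost all places, the gauges given by the special fibers correspond under these operations. This gives independence of $K$ and $\sK$. Finally, $\gamma\in\Spin(V)(\bQ)$ induces an isomorphism $X_\sK\to X_{\gamma\sK\gamma^{-1}}$ over $\overline\bQ$, which takes $Z(m,\varphi)$ to $Z(m,\gamma\varphi)$.
\end{proof}

Let $i_\fp(m,\varphi)\geq0$ be the intersection multiplicity at $\fp\notin S$ of the closures of $x$ and $Z(m,\varphi)$. For any place $v$, put
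\[
l_v(m,\varphi)=\sum_u\varphi(u)\,\delta_v(u)\geq0,
\]
the sum being over the branches at $v$. We omit $\varphi$ from the notation when $\varphi=\one_{\hat L}$.

\begin{proposition}\label{prop:localglobal}
We have
\[
[K:\bQ]\,h(m,\varphi)=\sum_{v\in S}n_v\,l_v(m,\varphi)+\sum_{\fp\notin S}i_\fp(m,\varphi)\log N\fp+O(m^{b/2}).
\]
In particular, $h(m,\varphi)\leq h(m,\varphi')+O(m^{b/2})$ for all $m$ such that $\varphi\leq\varphi'$ on vectors of norm $m$.
\end{proposition}

\begin{proof}
Use the gauges $|\cdot|_{\bB_v}$ at $v\in S$. By the product formula for $f_m(x)$, the left side equals
\[
\sum_vn_v\big(\log|f_m|_{(v)}-\log|f_m(x)|_v\big).
\]
At $\fp\notin S$, the summand is $\log N\fp$ times the intersection multiplicity of $x$ with the closure of $\divi f_m$. At $v\in S$, Lemma \ref{lem:branches} shows that $f_m$ is a unit on $\bB_v$ times $\prod_u\ell_u^{\varphi(u)}\prod_ig_i^{-a_i(m)}$, where $g_i$ is an equation of $D_i$. The unit contributes nothing, and the $\ell_u$ contribute $l_v(m,\varphi)$. Altogether the $D_i$ contribute $O(m^{b/2})$.

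For the last assertion, pass to a level that fixes both weights, lift $x$, and compare the two formulas term by term.
\end{proof}

\subsection{The size of the height}

\begin{proposition}\label{prop:size}
We have $h(m)\ll m^{b/2}\log 2m$ for all $m$, and $h(m)\gg m^{b/2}\log m$ for all large $m$ represented by $L$.
\end{proposition}

We first recall what is known for a maximal lattice $L$. There is a normal flat model $\cM$ over $\bZ$, with geometrically connected generic fiber and nonempty special fibers. It carries Cartier divisors $\cZ(m)$ parametrizing special endomorphisms of norm $m$. These are flat outside a finite set of primes that does not depend on $m$ \cite[\S4]{AGHMP18}. Let $\Phi_m$ be Bruinier's Green function for $\cZ(m)$, normalized to have singularity $-\log|\ell_u|^2$ along each branch. We use two facts.

\begin{enumerate}
\item[(a)] The classes of $(\cZ(m),\Phi_m)$ in $\widehat{\mathrm{CH}}{}^1(\cM)_\bQ$ are Fourier coefficients of a holomorphic modular form of weight $1+b/2$ \cite[Theorem 9.4.1]{HM20}.
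\item[(b)] Let $y$ be a fixed complex point on no special divisor, and let $u_y$ denote the projection of a lattice vector $u$ to the negative plane of $y$. By \cite[\S5]{SSTT22},
\[
\Phi_m(y)=\sum_{Q(u)=m}\log^+\frac{m}{|Q(u_y)|}-\beta_m'(0)+O(m^{b/2}).
\]
Here $\beta_m(s)$ is, up to normalization and a shift of the variable, the constant coefficient of a Poincar\'e series \cite[Theorem 1.9]{Bru02}. It has the form
\[
\beta_m(s)=\gamma(s)\,m^{b/2+s}\sum_{c\geq1}H_c(m)\,c^{-b/2-2s},
\]
with $\gamma$ holomorphic near $0$ and independent of $m$, and with $H_c(m)$ uniformly bounded. The value $\beta_m(0)$ is a fixed positive multiple of the degree of $Z(m)$, and $\beta_m(0)\asymp m^{b/2}$ \cite[\S\S3--4]{SSTT22}.
\end{enumerate}
Since $b/2>1$, the series may be differentiated termwise, and
\begin{equation}\label{eq:beta}
\beta_m'(0)=\beta_m(0)\log m+O(m^{b/2}).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:size}]
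\emph{Step 1: maximal lattices.}
By (a), we can choose $f_m$ in \eqref{eq:fm} to be a rational function on $\cM$, up to a rational power, with the following property. The arithmetic divisor $(\divi f_m,-\log|f_m|^2)$ differs from $(\cZ(m),\Phi_m)$ by a combination of finitely many fixed $(\cZ(m_i),\Phi_{m_i})$, with coefficients $O(m^{b/2})$.

Let $v$ be archimedean and let $y$ be the corresponding complex point. By \eqref{eq:delta}, the numbers $2\delta_v(u)$ and $\log^+(m/|Q(u_y)|)$ differ by $O(1)$. Both vanish unless $\|u\|_v\ll\sqrt m$. So (b) and Lemma \ref{lem:count}(1) give
\[
2\log|f_m|_{\bB_v}=-\Phi_m(y)+2l_v(m)+O(m^{b/2})=\beta_m'(0)+O(m^{b/2}).
\]

At a finite place $v\mid p$, choose a gauge extending the valuation of a generic point $\zeta$ of $\cM_{\bF_p}$. Outside a fixed finite set of places, $|f_m|_{(v)}=1$ by flatness. In view of \eqref{eq:beta}, it remains to show for each fixed $\zeta$ that
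\begin{equation}\label{eq:vertical}
\ord_\zeta\cZ(m)=o(m^{b/2}\log m).
\end{equation}
Let $\cO$ be the strict henselization at $\zeta$. It is a discrete valuation ring; let $\pi$ be a uniformizer and $e=\ord_\zeta p$. Let $L_j$ be the lattice of special endomorphisms over $\cO/\pi^j$. These lattices are positive definite, of rank at most $b+2$, and of finite index in $L_1$. Moreover
\[
\ord_\zeta\cZ(m)=\sum_{j\geq1}\#\{\lambda\in L_j:Q(\lambda)=m\}.
\]

Embed $L$ in a lattice $L^\diamond$ that is self-dual at $p$, as in \cite[\S\S4.4--4.5]{AGHMP18}, and let $\bV^\diamond$ be the resulting self-dual de Rham module over $\cO$. For $\lambda\in L_{ei}$, the realization of $\lambda$ in $\bV^\diamond/p^i$ is horizontal. It is orthogonal to $\omega$ and to the complement $L^\perp\subset L^\diamond$. Hence it is also orthogonal to the first and second derivatives of a generator of $\omega$ along derivations of $\cO$. By the Kodaira--Spencer isomorphism in characteristic zero, all these vectors together span $\bV^\diamond[1/p]$. So $p^{i-c}$ divides $Q(\lambda)$, for a constant $c$.

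Consequently only $O(\log m)$ terms of the sum are nonzero, and if $L_1\neq0$ then $[L_1:L_j]$ grows exponentially in $j$. By Lemma \ref{lem:count}(1), the terms with $j\leq\epsilon\log m$ contribute $O(\epsilon m^{b/2}\log m)$. By Lemma \ref{lem:count}(2), the others contribute $O_\epsilon(m^{b/2-\eta}\log m)$. This proves \eqref{eq:vertical}.

\emph{Step 2: arbitrary lattices.}
Choose a maximal lattice $L^+\supset L$. The upper bound follows from $\one_{\hat L}\leq\one_{\hat L^+}$. For the lower bound, let $P$ be the set of primes dividing $[L^+:L]$, and fix a large integer $j$. For $p\in P$, the set
\[
\{u\in L_p^+\setminus p^jL_p^+:\ Q(u)\in Q(L_p)\}
\]
is compact. As $\dim V\geq5$, the space $V_p$ is isotropic and $\Spin(V)(\bQ_p)$ is transitive on its nonzero vectors of any given norm. So this set is covered by finitely many translates $gL_p$ with $g\in\Spin(V)(\bQ_p)$. By strong approximation there are finitely many $\gamma_i\in\Spin(V)(\bQ)$ such that
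\[
\one_{\hat L^+}\leq\sum_i\one_{\gamma_i\hat L}+\sum_{p\in P}\one_{p^j\hat L^+}
\]
on all vectors whose norm is an integer represented by $L$.

Now $Z(m,\one_{p^j\hat L^+})$ is either zero or equal to $Z(m/p^{2j},\one_{\hat L^+})$. Its height is therefore at most $C'p^{-jb}m^{b/2}\log m+O_j(m^{b/2})$, with $C'$ independent of $j$. For $j$ large, the sum of these heights is less than half of $h(m,\one_{\hat L^+})$ for all large $m$. Propositions \ref{prop:formal} and \ref{prop:localglobal} finish the proof.
\end{proof}

\subsection{Bounds on local intersections}
Our main technical result is the following.

\begin{theorem}\label{thm:local}
Let $v$ be any place of $K$, and let $\rho_v$ be small enough.
\begin{enumerate}
\item If $x$ has real multiplication, then $l_v(m)=o(m^{b/2}\log m)$.
\item For every $c>0$, the number of $m\in[R,e^R]$ with $l_v(m)\geq c\,m^{b/2}\log m$ is bounded independently of $R\geq1$.
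\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:local}]
For $m\in\cE(x,S)$ all the $i_\fp(m)$ vanish. By Propositions \ref{prop:localglobal} and \ref{prop:size}, there is $c>0$ such that every large $m\in\cE(x,S)$ satisfies $l_v(m)\geq c\,m^{b/2}\log m$ for some $v\in S$. Both parts follow.
\end{proof}

The same argument shows that $\sum_{\fp\notin S}i_\fp(m)\log N\fp\asymp m^{b/2}\log m$ for all $m$ represented by $L$, outside a set of the kind described in Theorem \ref{thm:main}.

\section{Local structure of special divisors}\label{sec:lattice}

Call $u\in W_v$ \textbf{special} if $u\neq0$ and $u\in L(y)$ for some $y\in\bB_v$. Thus the special vectors of norm $m$ are the branches of $Z(m)$.

\begin{theorem}\label{thm:lattice}
Let $\rho_v$ be small enough. There are a subgroup $\Lambda_v\subset W_v$, free of rank at most $b+2$, and an integer $N\geq1$, with the following properties.
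\begin{enumerate}
\item $\Lambda_v$ contains every special vector.
\item $Q$ is rational valued and nondegenerate on $\Lambda_v$. It is positive definite if $v$ is finite.
\item If $u\in\Lambda_v$ and $y\in\bB_v$ satisfy $\ell_u(y)=0$, then $Nu\in L(y)$.
\end{enumerate}
\end{theorem}

For archimedean $v$ we take the Betti lattice, which has rank $b+2$, and $N=1$. For the rest of this section $v$ lies above a prime $p$.

\begin{lemma}\label{lem:bounded}
The special vectors form a bounded subset of $W_v$.
\end{lemma}

\begin{proof}
For $y\in\bB_v$, the semi-abelian model of $A_y$ over a finite extension of $K_v$ defines a norm on $\Lie A_y$. Endomorphisms of $A_y$ have operator norm at most one. By Gabber's lemma \cite[\S1]{Del85}, $A$ extends to a semi-abelian scheme over a proper integral model of a proper cover of $X$. So on the affinoid $\bB_v$ these norms are uniformly equivalent to the norm given by a fixed trivialization of $\Lie A$.

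The bundle $\omega^\perp/\omega$ acts on $\Lie A$ by Clifford multiplication, so that $\alpha\alpha'+\alpha'\alpha=[\alpha,\alpha']$. An element $u\in L(y)$ acts through its image in this bundle. Apply the Clifford relation to $u$ and to the section $\partial\omega(z)/\partial z_i$ of $\omega^\perp$. It shows that the partial derivatives
\[
\frac{\partial\ell_u}{\partial z_i}(y)=\Big[\frac{\partial\omega}{\partial z_i}(y),u\Big]
\]
are bounded independently of $y$ and of $u\in L(y)$. By Lemma \ref{lem:branches}, this bound holds at every zero of $\ell_u$ in $\bB_v$.

We saw in the proof of that lemma that the normalized reduction of $\ell_u$ is irreducible. It therefore has a smooth zero over $\overline\bF_p$. By Hensel's lemma this lifts to a zero of $\ell_u$ at which the gradient has norm $|\ell_u|_{\bB_v}/\rho_v$. Hence $|\ell_u|_{\bB_v}$ is bounded, and so is $\|u\|_v$.
\end{proof}

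\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Put $r=b+3$ and $L^\sharp=L\perp\bZ e_1\perp\dots\perp\bZ e_r$, with $Q(e_i)=1$. Shrinking the level does not change a small polydisc around $x$ over $\overline{K_v}$. So we may assume that $X$ maps to a GSpin Shimura variety of neat level for $L^\sharp$. For a point $y$ of $X$ we have
\[
L^\sharp(y)=L(y)\oplus\bZ e_1\oplus\dots\oplus\bZ e_r .
\]
The larger variety has period coordinates $(z,t)$ at $x$, where $t_i$ is the coordinate along $e_i$. For small $\rho_v$, let $\bB^\sharp$ be its polydisc of radius $\rho_v$. Then $\bB_v$ is the locus $t=0$ in $\bB^\sharp$, and Lemma \ref{lem:branches} applies to $\bB^\sharp$.

Let $u_1,\dots,u_r$ be special vectors and let $q$ be a power of $p$. The vector $qu_i+e_i$ lies in $L^\sharp(y_i)$ for some $y_i\in\bB_v$. The corresponding branches in $\bB^\sharp$ have equations
\[
2t_i+q\,\ell_{u_i}(z,t)=0,\qquad 1\leq i\leq r .
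\]
By Lemma \ref{lem:bounded} there is $q_0$, independent of the $u_i$, such that for $q\geq q_0$ the map $t\mapsto-\frac q2\big(\ell_{u_i}(0,t)\big)_i$ is a contraction of the polydisc $\|t\|_v\leq\rho_v$. Its fixed point gives a point $y^\sharp\in\bB^\sharp$ on all $r$ branches. By Lemma \ref{lem:branches},
\begin{equation}\label{eq:common}
qu_1+e_1,\ \dots,\ qu_r+e_r\in L^\sharp(y^\sharp).
\end{equation}
We draw three conclusions from the fact that $L^\sharp(y^\sharp)$ is a positive definite integral lattice.

First, $q_0^2[u,u']\in\bZ$ for any two special vectors $u,u'$.

Second, let $u=\sum a_iu_i$ with integers $a_i$, not all zero. Then $w_q=qu+\sum a_ie_i$ belongs to $L^\sharp(y^\sharp)$, so $q^2Q(u)+\sum a_i^2>0$. Letting $q$ grow gives $Q(u)\geq0$. If $Q(u)=0$, then all the $w_q$ are branches in $\bB^\sharp$ of one special divisor. There are finitely many such branches, so $u=0$. Thus $Q$ is positive definite on the $\bQ$-span of any $r$ special vectors.

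Third, the Gram determinant of $r=b+3$ vectors of $W_v$ vanishes. So any $r$ special vectors are linearly dependent over $\bQ$.

Hence the $\bQ$-span of all special vectors has a basis $u_1,\dots,u_s$ of special vectors, with $s\leq b+2$, and it is positive definite. Let $\Lambda_v$ be the group generated by the special vectors. By the first conclusion it lies in $q_0^{-2}$ times the dual of $\bigoplus\bZ u_i$. So it is a lattice, and (1) and (2) hold.

For (3), choose $N_0\geq1$ with $N_0\Lambda_v\subset\bigoplus\bZ u_i$. Let $u\neq0$ and write $N_0u=\sum a_iu_i$. By \eqref{eq:common}, the vector $w=q_0N_0u+\sum a_ie_i$ is a branch in $\bB^\sharp$. If $y\in\bB_v$ and $\ell_u(y)=0$, then $\ell_w(y)=0$. So $w\in L^\sharp(y)$ by Lemma \ref{lem:branches}, and hence $q_0N_0u\in L(y)$.
\end{proof}

\section{Diophantine approximation for special vectors}\label{sec:dioph}

Fix a place $v$ and a Euclidean norm $H$ on $\Lambda_v$, with $H\geq1$ on nonzero vectors. Special vectors satisfy $H(u)^2\asymp Q(u)$. This is clear for finite $v$, and follows from the compactness of $\bB_v$ for archimedean $v$. Since $x$ lies on no special divisor, Theorem \ref{thm:lattice}(3) shows that $\xi$ is injective on $\Lambda_v$.

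Let $0\neq u\in\Lambda_v$. If $v$ is archimedean, then $\|u\|_v\asymp H(u)$. If $v$ is finite, then $1\gg\|u\|_v\gg|Q(u)|_v^{1/2}\gg H(u)^{-1}$. So in both cases \eqref{eq:delta} gives
\begin{equation}\label{eq:deltaxi}
\delta_v(u)=-\log|\xi(u)|_v+O(\log2H(u)).
\end{equation}

\subsection{Liouville's inequality and Runge's method}

\begin{proposition}\label{prop:liouville}
Let $u$ range over the nonzero vectors of $\Lambda_v$.
\begin{enumerate}
\item We have $\delta_v(u)=O\big(H(u)^b\log2H(u)\big)$.
\item If $x$ has real multiplication, then $\delta_v(u)=o\big(H(u)^b\log H(u)\big)$ as $H(u)\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $\delta_v(u)>0$, then $\ell_u$ has a zero in $\bB_v$. So $Nu$ is a branch of $Z(m)$, where $m=Q(Nu)\ll H(u)^2$, and $\delta_v(u)\leq l_v(m)$. Apply Proposition \ref{prop:localglobal} with $v\in S$. Its local terms are nonnegative, so the claim follows from Proposition \ref{prop:size}.

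(2) Lift $x$ to a point $\tau$ of the period domain. Let $e$ be a non-scalar self-adjoint endomorphism of the Hodge structure $\tau$, scaled so that $Q'(u)=[u,eu]$ is integral on $L$. The form $Q'$ is a Hodge tensor. By Deligne's theorem on absolute Hodge classes \cite{Del82}, applied to $A_x$, the Galois representation on $\hat L$ attached to $x$ preserves $Q'$ after a finite extension of $K$. We make this extension now. The field $K$ will not change again.

Let $\ell$ be a large prime, so that $Q$ is nondegenerate modulo $\ell$ and $Q'$ is not proportional to $Q$ modulo $\ell$. For $c\in\bF_\ell$, let $\varphi_c$ be the characteristic function of
\[
\{u\in\hat L\setminus\ell\hat L:\ Q'(u)\equiv c \bmod\ell\}.
\]

\emph{Step 1: each piece has small height.} We claim that
\begin{equation}\label{eq:piece}
h(m,\varphi_c)\leq\frac8\ell\,h(m)+O_\ell(m^{b/2}).
\end{equation}
Let $a\in\bF_\ell$. The quadric $Q=a$ in $L/\ell L$ has at least $\ell^{b+1}/2$ nonzero points, and $\Spin(L/\ell L)$ permutes them transitively. The quadric is absolutely irreducible and $Q'-c$ does not vanish on it. So at most $4\ell^b$ of its points satisfy $Q'=c$.

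By strong approximation, there is a finite set $\Gamma\subset\Spin(V)(\bQ)$ of elements stabilizing $L$ which maps bijectively to $\Spin(L/\ell L)$. The count above gives the pointwise inequality
\[
\ell\sum_{\gamma\in\Gamma}\gamma\varphi_c\leq8\,\#\Gamma\cdot\one_{\hat L}.
\]
Now \eqref{eq:piece} follows from Propositions \ref{prop:formal} and \ref{prop:localglobal}.

\emph{Step 2: the pieces are visible over $K$.} Let $\sK'\subset\sK$ be the stabilizer of $Q'$ modulo $\ell$. The Galois representation of $x$ takes values in $\sK'$. So the point $x'$ of $M_{\sK'}$ defined by $\tau$ is $K$-rational, and the component $X_{\sK'}$ through it is defined over $K$. Each $\varphi_c$ is $\sK'$-invariant. We may therefore apply Proposition \ref{prop:localglobal} to $x'$ and $\varphi_c$ \emph{over the field $K$}.

To do so we enlarge $S$ and use a smaller polydisc $\bB_v'\subset\bB_v$, over which the cover has a section through $x'$. By \eqref{eq:delta}, the new proximity function is $\delta_v'=\delta_v+O_\ell(1)$.

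Suppose that $\delta_v'(u)>0$. Then $\ell_u$ has a zero $y\in\bB_v'$, and $Nu\in L(y)$. Write $Nu=\ell^j\lambda$ with $\lambda\in L(y)\setminus\ell L(y)$. Then $\lambda$ is a branch of $Z(m,\varphi_c)$ for some $c$, where $m=Q(\lambda)\leq N^2Q(u)$. Hence
\[
\delta_v'(u)=\delta_v'(\lambda)\leq[K:\bQ]\,h(m,\varphi_c)+O_\ell(m^{b/2}).
\]
By \eqref{eq:piece} and Proposition \ref{prop:size}, we obtain for all $u\neq0$
\[
\delta_v(u)\leq\frac{C'}{\ell}H(u)^b\log2H(u)+O_\ell\big(H(u)^b\big),
\]
with $C'$ independent of $\ell$. Since $\ell$ is arbitrarily large, (2) follows.
\end{proof}

\subsection{A gap principle}
We will use the following consequence of Cramer's rule. Let $u_1,\dots,u_s\in\Lambda_v$ be linearly independent and let $w\in\Lambda_v$ lie in their rational span. Suppose that all these vectors have length at most $T$. Then $a_0w=\sum a_iu_i$ for integers $a_i=O(T^{b+2})$ with $a_0\neq0$. Therefore
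\begin{equation}\label{eq:cramer}
|\xi(w)|_v\ll T^{b+2}\max_i|\xi(u_i)|_v .
\end{equation}
For archimedean $v$, this holds for every $w$ of length at most $T$ in the real span.

\begin{proposition}\label{prop:gap}
Let $c>0$. The number of $m\in[R,e^R]$ such that $Z(m)$ has a branch $u$ with $\delta_v(u)\geq c\,m^{b/2}\log m$ is bounded independently of $R\geq1$.
\end{proposition}

\begin{proof}
We may assume that $R$ is large. Let $m_1<\dots<m_k$ be such integers, with branches $u_1,\dots,u_k$. The spaces $U_i=\bQ u_i+\dots+\bQ u_k$ decrease with $i$, so they take at most $b+2$ values. It suffices to bound the number of $i$ for which $U_i$ is a given space $U$. Let $j$ be the largest such index.

Let $w$ be a shortest nonzero vector of $U\cap\Lambda_v$. The space $U$ has a basis among $u_j,\dots,u_k$. So \eqref{eq:deltaxi} and \eqref{eq:cramer} give
\[
\delta_v(w)\geq c\,m_j^{b/2}\log m_j-O(\log m_k)\geq\frac c2\,m_j^{b/2}\log m_j ,
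\]
because $\log m_k\leq R\leq m_j$. By Proposition \ref{prop:liouville}(1), $H(w)\gg\sqrt{m_j}$. Thus $U\cap\Lambda_v$ has a bounded number of vectors of length $O(\sqrt{m_j})$. The vectors $u_i$ with $U_i=U$ are distinct and are all of this kind.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{sec:proof}

Let $\delta_v^{\max}(m)$ be the largest proximity of a branch of $Z(m)$ at $v$, and zero if there is no branch.

\begin{proposition}\label{prop:closest}
For every $\epsilon>0$ there is $C_\epsilon$ such that, for all large $m$,
\[
l_v(m)\leq\epsilon\,m^{b/2}\log m+C_\epsilon\,\delta_v^{\max}(m).
\]
\end{proposition}

\begin{proof}
We may assume $\Lambda_v\neq0$. Choose $C$ so that all branches of $Z(m)$ satisfy $H(u)\leq C\sqrt m$, and use Lemma \ref{lem:count} with this $C$. Let $n(t)$ be the number of branches with $\delta_v(u)\geq t$, so that
\[
l_v(m)=\int_0^\infty n(t)\,dt .
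\]
We split the integral at $\epsilon\log m$ and at $C_1\log m$, where $C_1$ is a large constant. It is enough to prove the inequality with $O(\epsilon)$ in place of $\epsilon$.

\emph{The head.} By Lemma \ref{lem:count}(1), the range $t\leq\epsilon\log m$ contributes $O(\epsilon m^{b/2}\log m)$.

\emph{The middle range.} Suppose $\delta_v(u)\geq\epsilon\log m$. If $v$ is finite, \eqref{eq:delta} gives $|\xi(u)|_v\ll m^{-\epsilon}$. This confines $u$ to a sublattice of finite index $\gg m^\epsilon$. If $v$ is archimedean, it gives $|\xi(u)|_v\ll m^{1/2-\epsilon}$. This confines $u$ to a symmetric convex body filling a fraction $O(m^{-\epsilon})$ of the ball. By Lemma \ref{lem:count}(2), the range $\epsilon\log m\leq t\leq C_1\log m$ contributes $O_\epsilon(m^{b/2-\eta}\log m)$.

\emph{The tail.} Let $t\geq C_1\log m$ with $n(t)>0$. Let $\Lambda_t$ be the saturation in $\Lambda_v$ of the group generated by the branches counted by $n(t)$. For $C_1$ large, \eqref{eq:deltaxi} and \eqref{eq:cramer} show that
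\begin{equation}\label{eq:tail}
|\xi(w)|_v\leq e^{-t/2}\quad\text{and}\quad\delta_v(w)\geq t/2\qquad\text{for }w\in\Lambda_t\text{ with }0<H(w)\leq C\sqrt m .
\end{equation}
For large $m$, the first inequality fails for a fixed nonzero vector of $\Lambda_v$. So $\Lambda_t\neq\Lambda_v$, and $\Lambda_t$ has rank at most $b+1$.

The form $Q$ is positive definite on $\Lambda_t\otimes\bR$. For finite $v$ this is Theorem \ref{thm:lattice}(2). For archimedean $v$, the first inequality in \eqref{eq:tail} holds on the real span. That span is therefore close to $\ker\xi$, on which $Q$ is positive definite.

Let $w$ be a shortest nonzero vector of $\Lambda_t$, and write $H(w)=\sqrt m/B(t)$. Lemma \ref{lem:count}(3) bounds $n(t)$, and Proposition \ref{prop:liouville}(1) applied to $w$ bounds $t$:
\[
n(t)\ll B(t)^{\,b-1/3},\qquad t\ll B(t)^{-b}\,m^{b/2}\log m .
\]
Hence the values of $t$ with $2^j\leq B(t)<2^{j+1}$ contribute $O(2^{-j/3}m^{b/2}\log m)$. Choose $J$ with $2^{-J/3}\leq\epsilon$. The values with $B(t)\geq2^J$ contribute $O(\epsilon m^{b/2}\log m)$ in total. For the remaining values we have $n(t)\ll2^{Jb}$ and $t\leq\delta_v^{\max}(m)$. They contribute $O(2^{Jb}\delta_v^{\max}(m))$.
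\end{proof}

\subsection*{The case of real multiplication}
By Proposition \ref{prop:liouville}(2), $\delta_v^{\max}(m)=o(m^{b/2}\log m)$. Proposition \ref{prop:closest} then gives $\limsup l_v(m)/(m^{b/2}\log m)\leq\epsilon$ for every $\epsilon>0$. This proves Theorem \ref{thm:local}(1).

\subsection*{The general case}
Apply Proposition \ref{prop:closest} with $\epsilon=c/2$. Every large $m$ with $l_v(m)\geq c\,m^{b/2}\log m$ then satisfies
\[
\delta_v^{\max}(m)\geq\frac{c}{2C_\epsilon}\,m^{b/2}\log m .
\]
Theorem \ref{thm:local}(2) follows from Proposition \ref{prop:gap}. This completes the proof of Theorem \ref{thm:main}. \hfill$\square$

\section{K3 surfaces and cubic fourfolds}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
Take $L=T$ with $Q(\alpha)=-\alpha^2/2$. It has signature $(b,2)$ with $b\geq3$. The Hodge structure on $T$ defines a point $x\in X(\bC)$ on no special divisor. If $E$ is neither $\bQ$ nor imaginary quadratic, its maximal totally real subfield is larger than $\bQ$. This subfield acts by self-adjoint endomorphisms \cite{Zar83}, so $x$ has real multiplication.

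Choose a polarization of $Y$. At suitable levels, $X$ has a finite map to the Shimura variety of the primitive cohomology. The period map from the moduli space of polarized K3 surfaces with level structure to that Shimura variety is \'etale and defined over $\overline\bQ$ \cite{Riz10,Mad15}. So $x$ is an algebraic point. After enlarging $K$, the fiber product gives an \'etale neighbourhood $U\to X$ of $x$, with a family of K3 surfaces whose fiber at the marked point is $Y$. The classes in $\Pic(Y_{\bar K})$ remain Hodge classes along this family. So they extend to line bundles on it, after refining $U$.

Enlarge $S$ so that these data extend over $\cO_{K,S}$, with $U\to X$ still \'etale. Let $m\notin\cE(x,S)$ be represented by $L$. Then for some $\fp\notin S$ there is a point $y\in Z(m)(\overline{K_\fp})$ with the same reduction as $x$. By Hensel's lemma, $y$ lifts to a point of $U$ with the same reduction as the marked point.

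By the Lefschetz theorem on $(1,1)$-classes, the K3 surface at $y$ has a line bundle of square $-2m$ orthogonal to the classes coming from $\Pic(Y_{\bar K})$. Its specialization to $Y_{\bar\fp}$ is the required class $\alpha$. Hence $\cE(Y,S)\subset\cE(x,S)$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Take for $L$ the primitive part of $H^4(Y_\bC,\bZ)$, with $Q(\alpha)=\alpha^2/2$. It has signature $(20,2)$ and represents every integer. The period map for cubic fourfolds is also \'etale and defined over $\overline\bQ$ \cite{And96,Mad15}. Since $Y$ is not special, its period point lies on no special divisor.

Let $m\equiv1\pmod3$ be prime. A vector of norm $m$ in $L$, together with the square of the hyperplane class, spans a lattice of discriminant $6m$. This lattice is saturated because $6m$ is squarefree. So the cubic fourfolds on $Z(m)$ lie on $\cC_{6m}$. We conclude from Theorem \ref{thm:main}(2), exactly as in the previous proof.
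\end{proof}

\end{document}
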